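\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Eb}{\overline{E}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\tb}{\bar{\tau}}
\newcommand{\cycb}{\overline{\operatorname{cyc}}}
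\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\St}{St}

\title{The Breuil--M\'ezard isomorphism when $l\neq p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a non-archimedean local field of residue characteristic $p$, let $G$ be an inner form of $GL_n(F)$, and let $l\neq p$ be any prime. We identify the Grothendieck groups of finitely generated smooth $l$-adic and mod $l$ representations of $G$ with explicit groups of cycles on the two fibres of the moduli space of Langlands parameters. Under these isomorphisms, reduction of representations becomes specialisation of cycles. In particular, we prove Shotton's $l\neq p$ Breuil--M\'ezard conjecture in the remaining case $l=2$, extend it to all compact open subgroups of all inner forms, and give a formula for the mod $l$ cycle map. No patching or automorphy lifting theorem is used.
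\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Breuil--M\'ezard conjecture predicts that the special fibres of local Galois deformation rings are governed by congruences between representations of a compact $p$-adic group. Shotton \cite{Sho18} formulated a version for $GL_n$ with coefficients of residue characteristic $l\neq p$, and proved it for $l>2$. In this article we prove it for every $l\neq p$ and every inner form of $GL_n$. We deduce it from a stronger statement: once the compact group is replaced by the whole $p$-adic group, both cycle maps become isomorphisms.

To state this we need some notation. Let $F$ be a non-archimedean local field, of any characteristic, with residue characteristic $p$, Weil group $W_F$ and inertia group $I_F$. Let $D$ be a central division algebra of dimension $d^2$ over $F$, let $G=GL_m(D)$, and put $n=md$. Fix a prime $l\neq p$ and an algebraic closure $\Eb$ of $\mathbb{Q}_l$, with ring of integers $\Ob$ and residue field $\Fb$. The letter $C$ always stands for one of $\Eb$ and $\Fb$.

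An \textbf{inertial type} over $C$ is an isomorphism class of continuous finite-dimensional $C$-representations of $I_F$ that extend to $W_F$. The types of dimension $n$ index the irreducible components, over $C$, of the moduli space of $n$-dimensional representations of $W_F$. If $\Zc_C$ is the free abelian group on these types, then specialisation of cycles is a homomorphism $\red:\Zc_{\Eb}\to\Zc_{\Fb}$. Call a type \textbf{relevant} if every inertial type that is a direct summand of it has dimension divisible by $d$, and let $\Zc^D_C\subset\Zc_C$ be spanned by the relevant types. When $D=F$, every type is relevant.

A relevant type $\tau$ over $\Eb$ determines a representation $\pi_\tau$ of $G$, parabolically induced from discrete series (section~\ref{sec:standard}). When $D=F$ one may take any generic irreducible representation whose parameter has type $\tau$. Let $R_C(G)$ be the Grothendieck group of the abelian category of \emph{finitely generated} smooth $C$-representations of $G$, write $\chi(V,\pi)=\sum_i(-1)^i\dim\Ext^i_G(V,\pi)$, and put
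\[\cyc(V)=\sum_{\tau\ \mathrm{relevant}}\chi(V,\pi_\tau)[\tau].\]

\begin{theorem*}
For every $l\neq p$ there is a unique homomorphism $\cycb$ such that
\begin{equation}\label{eq:main}
\begin{CD}
R_{\Eb}(G) @>{\cyc}>> \Zc^D_{\Eb}\\
@V{\red}VV @VV{\red}V\\
R_{\Fb}(G) @>{\cycb}>> \Zc^D_{\Fb}
\end{CD}
\end{equation}
commutes. Both $\cyc$ and $\cycb$ are isomorphisms. Moreover, there are $\Fb$-representations $\Pi_{\tb}$ of $G$, of finite length and finite injective dimension, such that
\[\cycb(V)=\sum_{\tb\ \mathrm{relevant}}\chi(V,\Pi_{\tb})[\tb].\]
\end{theorem*}

This is Theorem~\ref{thm:main}. To pass to deformation rings, let $E\subset\Eb$ be a sufficiently large finite extension of $\mathbb{Q}_l$, with integers $\Oc$ and residue field $\FF$, and let $\rb:G_F\to GL_n(\FF)$ be a continuous representation of the absolute Galois group. Let $R^\square(\rb)$ be its framed deformation ring and $R^\square(\rb,\tau)$ the quotient of type $\tau$, as in \cite{Sho18}. Write $Z(\cdot)$ for the cycle of a ring, and $Z(\rb,\tb)$ for the sum of those irreducible components of $\Spec R^\square(\rb)\otimes\FF$ that generically have type $\tb$. Applying the theorem to compactly induced representations gives (Corollary~\ref{cor:BM}):

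\begin{corollary*}
Let $K\subset G$ be a compact open subgroup and $\sigma$ a finite-dimensional smooth $\Eb$-representation of $K$. Write $\red(\sigma)=\sum_W n_W[W]$ with $W$ irreducible. Then
\[\sum_\tau\dim\Hom_K(\sigma^\vee,\pi_\tau)\,Z(R^\square(\rb,\tau)\otimes\FF)=\sum_W n_W\,\mathcal{C}_W,\]
where $\mathcal{C}_W$ is the effective cycle $\sum_{\tb}\dim\Hom_K(W^\vee,\Pi_{\tb})\,Z(\rb,\tb)$ and only relevant types appear in the sums.
\end{corollary*}

For $D=F$ and $K=GL_n(\Oc_F)$, the existence of cycles $\mathcal{C}_W$ satisfying these equations is \cite[Conjecture~4.5]{Sho18}. Shotton proved it for $l>2$ and $F/\mathbb{Q}_p$ by Taylor--Wiles--Kisin patching, leaving open the description of the $\mathcal{C}_W$. Yao \cite{Yao} treated local function fields, again for $l>2$. Shotton later gave a local proof for tamely ramified $\rb$ and representations inflated from the residue field \cite{Sho22}, and Dotto \cite{Dot25} transferred the conjecture from $GL_n(F)$ to $D^\times$. In characteristic zero the group $R_C(G)$ has been studied by Dat \cite{Dat00} and by Bartels and L\"uck \cite{BL}. Our definition of $\cyc$ is suggested by the categorical Langlands programme \cite{Zhu,EGH}, in which $\cyc(V)$ should be the cycle of a complex of coherent sheaves attached to $V$. We do not construct such complexes, and we prove nothing about groups other than $GL_m(D)$.

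The proof starts from the idea of \cite{Sho22} that the multiplicities in the special fibre are explained by the projectivity of the Gelfand--Graev representation of a finite general linear group. That idea alone says nothing about representations of $K$ that do not arise from type theory. We reach them by extending the Gelfand--Graev representation to a module over the whole depth zero Hecke algebra, adapting the automorphic construction of Kloosterman sheaves due to Gross and to Heinloth, Ng\^o and Yun \cite{HNY}. We show that this module has finite injective dimension, and that the Grothendieck group of the Hecke algebra is generated by modules induced from the finite group, even in characteristic $l$. Chinello's equivalence \cite{Chi18} carries both facts to arbitrary depth.

Section~\ref{sec:def} computes the specialisation of cycles. Section~\ref{sec:types} collects the results of type theory that we use. In section~\ref{sec:BM} we prove the main theorem, granted a theorem on depth zero Hecke algebras whose proof occupies section~\ref{sec:hecke}.

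\section{Deformation rings}\label{sec:def}

\subsection{Inertial types}
Let $\tilde P$ be the kernel of the maximal pro-$l$ quotient $I_F\to\ZZ_l$. It has pro-order prime to $l$, so we identify its smooth representations over $\Eb$ and over $\Fb$. Let $\theta$ run over representatives for the $W_F$-orbits of irreducible representations of $\tilde P$. The stabiliser $W_\theta$ of $\theta$ is the Weil group of a finite extension of $F$, whose residue field has order $q_\theta$, say. We have $W_\theta/\tilde P=\ZZ_l\rtimes\ZZ$, where $1\in\ZZ$ acts by $q_\theta$.

By \cite[Corollary~8.16]{Isa}, $\theta$ has a unique smooth extension to $W_\theta\cap I_F$ whose determinant has order prime to $l$. This extension is $W_\theta$-invariant, so it extends to a representation $\tilde\theta$ of $W_\theta$ over $\Ob$ with finite image. As in \cite[\S2.4.4]{CHT}, Clifford theory writes any continuous representation $\rho$ of $W_F$ as
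\[\rho\cong\bigoplus_\theta\Ind_{W_\theta}^{W_F}(\tilde\theta\otimes\rho_\theta),\qquad\rho_\theta=\Hom_{\tilde P}(\tilde\theta,\rho).\]
Let $\Sigma_\theta$ be the image under $\rho_\theta$ of $1\in\ZZ_l$. To give the inertial type of $\rho$ is to give the conjugacy classes of the $\Sigma_\theta$. These are arbitrary classes that are stable under the $q_\theta$th power map and have $l$-power roots of unity as eigenvalues.

By Jordan normal form, each inertial type is therefore uniquely a direct sum of the following \textbf{indecomposable} types.
\begin{itemize}
\item Over $\Fb$: the types $\tb(\theta,a)$ involving a single $\theta$, with $\Sigma_\theta$ a unipotent Jordan block of size $a$.
\item Over $\Eb$: the types $\tau(\theta,o,a)$ involving a single $\theta$, where $o$ is an orbit of $l$-power roots of unity under the $q_\theta$th power map and $\Sigma_\theta$ has one Jordan block of size $a$ for each element of $o$.
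\end{itemize}
Irreducible representations of $W_F$ are classified up to unramified twist by the $\theta$ over $\Fb$, and by the pairs $(\theta,o)$ over $\Eb$. If $r$ corresponds to $(\theta,o)$, then the Weil--Deligne representation $\operatorname{Sp}(r,a)$ has type $\tau(\theta,o,a)$.

We call a type over $\Eb$ \textbf{regular} if every $\Sigma_\theta$ has a cyclic vector; equivalently, if no two of its indecomposable summands have the same $(\theta,o)$. For a type $\tau$ over either field, write $\zeta(\tau)=\tau|_{\tilde P}$. This records exactly the sizes $a_\theta$ of the matrices $\Sigma_\theta$.

\subsection{Cycles}\label{sec:cycles}
Consider the $\Oc$-scheme of pairs $(\Sigma,\Phi)\in GL_a\times GL_a$ with $\Phi\Sigma\Phi^{-1}=\Sigma^q$. Let $\Nc(a,q)$ be the open and closed subscheme on which the eigenvalues of $\Sigma$ are $l$-power roots of unity. For $\zeta$ corresponding to $(a_\theta)_\theta$, put
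\[\Xf_\zeta=\prod_\theta\Nc(a_\theta,q_\theta).\]
We always take $E$ sufficiently large in terms of $\zeta$. The facts recalled in the rest of this subsection are proved in \cite{Sho18}, by arguments that use neither the parity of $l$ nor the characteristic of $F$.

The scheme $\Xf_\zeta$ is flat and equidimensional over $\Oc$. The irreducible components of each fibre are geometrically irreducible, and are the closures of the loci of fixed inertial type \cite[Theorem~2.5, Proposition~2.6]{Sho18}. Let $\Xf_\tau$ be the reduced closure in $\Xf_\zeta$ of the component of the generic fibre of type $\tau$. We define
\[\red[\tau]=Z(\Xf_\tau\otimes\FF)=\sum_{\tb}e(\tau,\tb)[\tb].\]

If $\rb|_{\tilde P}=\zeta$, then $R^\square(\rb)$ is a power series ring over a completed local ring of $\Xf_\zeta$ \cite[Lemma~2.3]{Sho18}. Pullback of cycles along the regular morphism $i:\Spec R^\square(\rb)\to\Xf_\zeta$ commutes with $\red$, and
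\begin{equation}\label{eq:pullback}
i^*[\tau]=Z(R^\square(\rb,\tau)),\qquad i^*[\tb]=Z(\rb,\tb);
\end{equation}
see \cite[Lemma~2.9 and the proof of Proposition~3.6]{Sho18}.

\subsection{Multiplicities}
The next result is essentially contained in \cite[\S2]{Sho22}. We include a short proof.

\begin{proposition}\label{prop:mult}
Let $\tb=\tb_1\oplus\dots\oplus\tb_r$ with each $\tb_i$ indecomposable. Then $e(\tau,\tb)$ is the number of tuples $(\tau_1,\dots,\tau_r)$ of regular types such that $\zeta(\tau_i)=\zeta(\tb_i)$ for all $i$ and $\bigoplus_i\tau_i\cong\tau$.
\end{proposition}

\begin{proof}
We treat a single $\theta$; in general, take the product over $\theta$ of the morphisms $c$ below. Write $q=q_\theta$, $\tb_i=\tb(\theta,a_i)$ and $a=\sum a_i$. Choose points $\rb_i=(\Sigma_i,\Phi_i)\in\Nc(a_i,q)(\FF)$ with $\Sigma_i$ a single Jordan block. After enlarging $\FF$ and scaling the $\Phi_i$, we may assume that for $i\neq j$ no ratio of an eigenvalue of $\Phi_i$ to an eigenvalue of $\Phi_j$ lies in $q^{\ZZ}$.

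We claim that the morphism
\[c:GL_a\times\prod_i\Nc(a_i,q)\to\Nc(a,q),\qquad(g,(\rho_i))\mapsto g\Big(\bigoplus_i\rho_i\Big)g^{-1}\]
is smooth at $(1,(\rb_i))$. Regard points of $\Nc(a,q)$ as representations of $\Delta=\ZZ[1/q]\rtimes\ZZ$. For $i\neq j$, the composition factors of $\Hom(\rb_j,\rb_i)$ over $\Fb$ are characters that are trivial on $\ZZ[1/q]$ and do not send $1\in\ZZ$ into $q^\ZZ$. So $H^1(\Delta,\Hom(\rb_j,\rb_i))=0$, by inflation--restriction. Let $A\to A/I$ be a small extension of artinian local $\Oc$-algebras, and let $\rho$ be a lift of $\bigoplus\rb_i$ to $A$ that is block diagonal modulo $I$. Its off-diagonal blocks form a cocycle, hence a coboundary. Thus $\rho$ is conjugate under $1+M_a(I)$ to a block diagonal lift, which proves the claim.

Let $Y$ be the open subscheme of the source on which $c$ is smooth and each $\Sigma_i$ is cyclic. A tuple $\boldsymbol\tau=(\tau_i)$ of regular types with $\zeta(\tau_i)=\zeta(\tb_i)$ is determined by its characteristic polynomials $f_i\in\Oc[x]$. Let $Y_{\boldsymbol\tau}\subset Y$ be the closed subscheme on which $\Sigma_i$ has characteristic polynomial $f_i$ for every $i$. These subschemes cover $Y$ and have disjoint generic fibres. As $f_i$ reduces to $(x-1)^{a_i}$, they all have the same non-empty special fibre $\overline Y$.

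Each $Y_{\boldsymbol\tau}$ is smooth over $\Oc$. This may be checked on the smooth cover given by choosing a cyclic vector $v_i$ for each $\Sigma_i$. The pair $(\Sigma_i,v_i)$ is equivalent to the basis $(\Sigma_i^jv_i)_{0\le j<a_i}$. Since $f_i(\Sigma_i^q)=0$, a matrix $\Phi_i$ with $\Phi_i\Sigma_i=\Sigma_i^q\Phi_i$ is equivalent to an arbitrary vector $\Phi_iv_i$. So the cover is open in an affine space.

As $c|_Y$ is smooth, $c^*[\tau]$ is the sum of the $Z(Y_{\boldsymbol\tau})$ with $\bigoplus\tau_i\cong\tau$. Likewise $c^*[\tb']$ is $Z(\overline Y)$ if $\tb'=\tb$, and is zero otherwise. The proposition follows from the identity $\red c^*[\tau]=c^*\red[\tau]$.
\end{proof}

\begin{corollary}\label{cor:mult}\leavevmode
\begin{enumerate}
\item Let $\tau=\bigoplus_i\tau(\theta_i,o_i,a_i)$, and suppose that $o_i=o_j$ whenever $\theta_i=\theta_j$. Then $\red[\tau]=[\bigoplus_i\tb(\theta_i,a_i|o_i|)]$.
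\item We have $\red(\Zc^D_{\Eb})=\Zc^D_{\Fb}$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), a regular summand of $\tau$ involving a single $\theta$ is indecomposable and is determined by its restriction to $\tilde P$; now apply the proposition. For (2), if $\tau$ is relevant and $e(\tau,\tb)\neq0$, then $d$ divides each $\dim\tau_i=\dim\tb_i$, so $\tb$ is relevant. Surjectivity follows from (1) with every $o_i=\{1\}$.
\end{proof}

\section{Types}\label{sec:types}

We write $\times$ and $\prod$ for parabolic induction, both for finite and for $p$-adic groups. In the $p$-adic case it is normalised using a fixed square root of $p$ in $\Ob$.

\subsection{The representations $\pi_\tau$}\label{sec:standard}
The local Langlands correspondence \cite{HT,LRS} and the Jacquet--Langlands correspondence \cite{DKV,Bad} give a bijection $\tau\mapsto\delta(\tau)$ from indecomposable types over $\Eb$ of dimension $jd$ to essentially square-integrable representations of $GL_j(D)$, taken up to unramified twist. We call $j$ the \textbf{degree} of $\delta(\tau)$. Given $(\theta,o)$, let $b\geq1$ be minimal such that $\tau(\theta,o,b)$ is relevant. Then $\rho=\delta(\tau(\theta,o,b))$ is cuspidal, and $\delta(\tau(\theta,o,ab))$ is the generalised Steinberg representation $\St(\rho,a)$; see \cite{DKV,Tad}. Every inertial class of cuspidal representations arises from a unique pair $(\theta,o)$, and we write $\theta(\rho)=\theta$.

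For a relevant type $\tau$ with indecomposable summands $\tau_i$, put
\[\pi_\tau=\prod_i\delta(\tau_i).\]
The restriction of $\pi_\tau$ to a compact open subgroup does not depend on the unramified twists, by Mackey's formula. Nor does it depend on the order of the factors, since the semisimplification of $\pi_\tau$ does not.

A Bernstein component of $\Rep_{\Eb}(G)$ is given by a formal sum $\sfr=\sum_ja_j[\rho_j]$, of total degree $m$, of distinct inertial classes of cuspidal representations. We say that $\tau$ belongs to $\sfr$ if $\pi_\tau$ does. Such types are indexed by tuples $\mu=(\mu_j)$ of partitions of the $a_j$, through
\[\pi_{\tau_\mu}=\prod_j\prod_h\St(\rho_j,\mu_j(h)).\]
They all have the same restriction $\zeta(\sfr)$ to $\tilde P$. Exactly one is regular, namely the one for which each $\mu_j$ has a single part.

\subsection{Finite general linear groups}\label{sec:finite}
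Let $\Gc=\prod_iGL_{m_i}(k_i)$, where each $k_i$ is a finite field of characteristic $p$ equipped with an automorphism $\gamma$. The letter $f$ will denote a monic irreducible polynomial other than $x$, of degree at most $m_i$, over one of the $k_i$; the index $i$ is part of the datum. We write a semisimple conjugacy class of $\Gc$ as $s=\prod_jf_j^{a_j}$, with the $f_j$ distinct.

Green's parametrisation attaches to $f$ a cuspidal $\Eb$-representation $\sigma_f$, compatibly with $\gamma$. Let $\Ec(s)$ be the set of irreducible $\Eb$-representations of $\Gc$ with cuspidal support $\sum a_j\sigma_{f_j}$, and let $\St(f,a)$ be the non-degenerate member of $\Ec(f^a)$. Let $s^\circ$ be the prime-to-$l$ part of $s$, and $f^\circ$ the minimal polynomial of the prime-to-$l$ part of a root of $f$. Let $\Gamma$ be the Gelfand--Graev representation of $\Gc$ over $\Ob$. It is induced from a $p$-group, and so is projective. We use three standard facts.

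\begin{enumerate}
\item[(F1)] Each member of $\Ec(s)$ has the form $\prod_j\nu_j$ with $\nu_j\in\Ec(f_j^{a_j})$. The representations $\prod_j\prod_h\St(f_j,\mu_j(h))$, where $\mu_j$ runs over partitions of $a_j$, are a basis of $\ZZ\Ec(s)$ (\cite{Zel}; see \cite[\S6.3]{Sho18}).
\item[(F2)] $\Gamma\otimes\Eb=\bigoplus_s\Gamma_s$, where $\Gamma_s=\prod_j\St(f_j,a_j)$ \cite{Zel}.
\item[(F3)] If $t=t^\circ$, then the central idempotent attached to $\bigcup_{s^\circ=t}\Ec(s)$ lies in $\Ob[\Gc]$ \cite{BM}. The reduction of a member of $\Ec(s)$ is a $\ZZ$-linear combination of reductions of members of $\Ec(s^\circ)$ \cite[Theorem~5.1]{GH}.
\end{enumerate}
Fact (F3) holds for every $l\neq p$, since general linear groups have connected centre and no bad primes.

Write $f\sim f'$ if $f$ and $f'$ have the same index $i$ and are conjugate under a power of $\gamma$. Write $s\sim s'$ if their irreducible factors, counted with multiplicity, can be matched in equivalent pairs. Choose a representative in each class of polynomials, beginning with the classes for which $f=f^\circ$, in such a way that $f^\circ$ is a representative whenever $f$ is. Call $s$ \textbf{normalised} if all its factors are representatives. Every $s$ is equivalent to exactly one normalised class, and $s^\circ$ is normalised if $s$ is.

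\subsection{Reduction to depth zero}\label{sec:depthzero}
Let $G'=\prod_iGL_{m_i}(D_i)$, where the $D_i$ are central division algebras over local fields of residue characteristic $p$. Let $k_i$ be the residue field of $D_i$, with the automorphism $\gamma$ induced by conjugation by a uniformiser. Let $K_1$ be the kernel of $\prod GL_{m_i}(\Oc_{D_i})\to\Gc$. For a $\ZZ[1/p]$-algebra $A$, let $H_A$ be the convolution algebra of compactly supported, $K_1$-bi-invariant, $A$-valued functions on $G'$. It contains $A[\Gc]$.

Type theory attaches to each semisimple endo-class of $G$ the following data: a group $G'$ as above; a compact open subgroup $J\subset G$, with an open normal pro-$p$ subgroup $J^1$ such that $J/J^1=\Gc$; and a smooth representation $\kappa$ of $J$ on a finite free $\Ob$-module. In \cite{SS16,Chi18} these are $B_L^\times$, $\mathbf J_{\max}$ and $\boldsymbol\kappa_{\max}$. The same data serve over $\Eb$ and over $\Fb$, because $\beta$-extensions reduce to $\beta$-extensions \cite[\S2]{MSt}. We fix one choice for each semisimple endo-class and refer to it by $\kappa$. The functors
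\[\II(\nu)=\cInd_J^G(\kappa\otimes\nu),\qquad\KK(\pi)=\Hom_{J^1}(\kappa,\pi)\]
between $\Rep_C(\Gc)$ and $\Rep_C(G)$ are exact, and $\II$ is left adjoint to $\KK$. The following theorem assembles results of Chinello, M\'inguez, S\'echerre, Stevens and Vign\'eras.

\begin{theorem}\label{thm:types}\leavevmode
\begin{enumerate}
\item There is a decomposition $\Rep_C(G)=\prod_\kappa\Rep_C(G)_\kappa$. The functor $\KK$ attached to $\kappa$ kills the other factors, and lifts to an equivalence from $\Rep_C(G)_\kappa$ to the category of $H_C$-modules.
\item For fixed $\kappa$, each $f$ determines an inertial class of cuspidal $\Eb$-representations $\rho_f$, whose degree is $\deg f$ times a constant depending only on the index $i$. We have $[\rho_f]=[\rho_{f'}]$ if and only if $f\sim f'$. The Bernstein components of $\Rep_{\Eb}(G)_\kappa$ are the $\sfr(s)=\sum a_j[\rho_{f_j}]$, and $\II(\nu)$ lies in $\sfr(s)$ for $\nu\in\Ec(s)$.
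\item If $s$ is normalised and $\tau_\mu$ belongs to $\sfr(s)$, then the part of $\KK(\pi_{\tau_\mu})$ lying in $\Ec(s)$ is $\prod_j\prod_h\St(f_j,\mu_j(h))$.
\item We have $\theta(\rho_f)=\theta(\rho_{f'})$ if and only if $f^\circ\sim f'^\circ$. Bernstein components belonging to different $\kappa$ have different $\zeta$.
\end{enumerate}
\end{theorem}

\begin{proof}
The decomposition in (1) is obtained by grouping the blocks of \cite{SS16} by endo-class. The equivalence, and its compatibility with $\KK$, are proved in \cite[\S5]{Chi18} over any algebraically closed field of characteristic different from $p$.

For compatible choices of $\beta$-extensions on Levi subgroups, $\KK$ commutes with parabolic induction \cite[\S\S5--6]{SS16}. Let $\rho_f$ be a cuspidal representation containing the maximal simple type built from $\sigma_f$. The classification of cuspidal representations by such types \cite[\S3]{MSt} gives the assertions about $\rho_f$. Moreover $\KK(\rho_f)=\bigoplus_{f'\sim f}\sigma_{f'}$ \cite[Lemme~5.3]{MSt}, and the rest of (2) follows.

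For the same reasons, (3) reduces to the case of $\St(\rho_f,a)$. This is the unique residually non-degenerate subquotient of the induced representation defining it (\cite[\S8.1 and Remarque~8.14]{MSc}; see \cite[\S3.1]{SS19}). So $\KK(\St(\rho_f,a))$ contains $\St(f,a)$. The cuspidal Jacquet module of $\St(\rho_f,a)$ is irreducible, and $\KK$ commutes with Jacquet functors \cite[\S5.4]{MSt}. Hence $\Hom_\Gc(\sigma_f\times\dots\times\sigma_f,\KK(\St(\rho_f,a)))$ is one-dimensional, and there is no further constituent in $\Ec(f^a)$. For $D=F$, part (3) goes back to \cite{SZ}.

For (4), let $\rho$ and $\rho'$ be cuspidal of degrees $j$ and $j'$. The supercuspidal support of the reduction of an integral twist of $\rho$ involves a single inertial class. This class determines, and is determined by, the endo-class of $\rho$ together with the class of $f^\circ$, where $\rho=\rho_f$ \cite{MSt,SS19}. Thus $\rho$ and $\rho'$ have the same such class exactly when $\St(\rho,j')$ and $\St(\rho',j)$ are $l$-linked in the sense of \cite{SS19}, that is, have the same inertial supercuspidal support modulo $l$. It is proved in \cite{SS19}, using \cite{MSj}, that two discrete series representations are $l$-linked if and only if their Jacquet--Langlands transfers are. For the split group, the Langlands correspondence on supercuspidal supports is compatible with reduction modulo $l$ and induces a bijection modulo $l$ \cite{Vig}. So the transfers are $l$-linked if and only if $\theta(\rho)=\theta(\rho')$. This proves the first assertion. It also shows that $\theta(\rho)$ determines the endo-class of $\rho$, which gives the second.
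\end{proof}

The representation $\zeta(\sfr)$ records, for each $\theta$, the total degree of the cuspidal representations $\rho$ in $\sfr$ with $\theta(\rho)=\theta$. So, for fixed $\kappa$, parts (2) and (4) give
\begin{equation}\label{eq:blocks}
\zeta(\sfr(s))=\zeta(\sfr(s'))\iff s^\circ\sim s'^\circ.
\end{equation}

\section{The Breuil--M\'ezard conjecture}\label{sec:BM}

In this section we assume the following theorem, which is proved in section~\ref{sec:hecke}.

\begin{theorem}\label{thm:hecke}
Let $H=H_C$ be as in section~\ref{sec:depthzero}, and let $H_0=C[\Gc]$.
\begin{enumerate}
\item The ring $H$ is left noetherian. The Grothendieck group of finitely generated $H$-modules is generated by the $H\otimes_{H_0}\nu$, with $\nu$ an irreducible representation of $\Gc$.
\item A finite-dimensional $H$-module that is projective over $H_0$ has finite injective dimension.
\item There is an $H$-module $M$ whose restriction to $H_0$ is $\Gamma\otimes C$.
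\item If $C=\Eb$, then the isomorphism class of $H\otimes_{H_0}\prod_j\nu_j$ is unchanged when one factor $\nu_j$ is twisted by $\gamma$. Here each $\nu_j$ is a representation of a general linear group over some $k_i$.
\end{enumerate}
\end{theorem}

\subsection{Reduction maps}
Submodules of finitely generated smooth $\Oc[G]$-modules are finitely generated \cite{DHKM}. A finitely generated $\Eb$-representation $V$ is defined over some finite extension $E$. Choose a finitely generated $\Oc[G]$-submodule $V^0$ spanning an $E$-form of $V$, and put $\red[V]=[V^0\otimes_\Oc\Fb]$. The usual argument for finite groups \cite[Theorem~32]{Ser} shows that this defines a homomorphism
\[\red:R_{\Eb}(G)\to R_{\Fb}(G).\]
It commutes with compact induction from compact open subgroups, and hence with $\II$. We write $R_{\Eb}(G)=\bigoplus_\sfr R_\sfr$ for the decomposition by Bernstein components.

\begin{lemma}\label{lem:gen}
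The map $\red:R_{\Eb}(G)\to R_{\Fb}(G)$ is surjective. If $s$ is normalised, then $R_{\sfr(s)}$ is generated by the $\II(\nu)$ with $\nu\in\Ec(s)$.
\end{lemma}

\begin{proof}
By adjunction, the equivalence of Theorem~\ref{thm:types}(1) takes $\II(\nu)$ to $H\otimes_{H_0}\nu$. So Theorem~\ref{thm:hecke}(1) shows that the $\II(\nu)$, for varying $\kappa$ and $\nu$, generate $R_C(G)$. Surjectivity now follows from the case of finite groups \cite[Theorem~33]{Ser}. If $s'\sim s$ and $\nu'\in\Ec(s')$, then (F1) and Theorem~\ref{thm:hecke}(4) show that $\II(\nu')\cong\II(\nu)$ for a sum $\nu$ of members of $\Ec(s)$. Together with Theorem~\ref{thm:types}(2), this gives the second assertion.
\end{proof}

\subsection{Cycle map}
Let $\pi$ be an admissible $C$-representation of $G$ of finite injective dimension. A finitely generated representation $V$ has a resolution by finitely generated projectives. So $\chi(V,\pi)$ is finite, and defines a homomorphism $R_C(G)\to\ZZ$. By Theorem~\ref{thm:hecke}(2), this applies to every $\Eb$-representation of finite length.

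\begin{lemma}\label{lem:euler}
Let $\pi$ be as above, let $K\subset G$ be a compact open subgroup, and let $K'$ be an open normal pro-$p$ subgroup of $K$. Then $\pi^{K'}$ is projective over $C[K/K']$. For every finite-dimensional smooth representation $\sigma$ of $K$,
\[\chi(\cInd_K^G\sigma,\pi)=\dim\Hom_K(\sigma,\pi).\]
\end{lemma}

\begin{proof}
If $K'$ acts trivially on $\sigma$, then $\Ext^i_G(\cInd_K^G\sigma,\pi)=\Ext^i_{K/K'}(\sigma,\pi^{K'})$. So $\pi^{K'}$ has finite injective dimension over the self-injective algebra $C[K/K']$. It is therefore both injective and projective.
\end{proof}

\begin{definition}
For $V\in R_{\Eb}(G)$, put $\cyc(V)=\sum_\tau\chi(V,\pi_\tau)[\tau]\in\Zc^D_{\Eb}$, where $\tau$ runs over the relevant types of dimension $n$.
\end{definition}

The sum is finite because $V$ meets only finitely many Bernstein components. By Lemmas~\ref{lem:gen} and~\ref{lem:euler}, it is independent of the choices made in defining $\pi_\tau$.

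\begin{proposition}\label{prop:char0}
The map $\cyc$ is an isomorphism. It takes $R_\sfr$ onto the span $\Zc_\sfr$ of the types belonging to $\sfr$.
\end{proposition}

\begin{proof}
Write $\sfr=\sfr(s)$ with $s$ normalised, and consider
\[\ZZ\Ec(s)\xrightarrow{\ \II\ }R_\sfr\xrightarrow{\ \cyc\ }\Zc_\sfr.\]
The composite has matrix entries $\dim\Hom_\Gc(\nu,\KK(\pi_{\tau_\mu}))$, so it is bijective by Theorem~\ref{thm:types}(3) and (F1). The first map is surjective by Lemma~\ref{lem:gen}. Hence both maps are bijective.
\end{proof}

\subsection{The representations $\Pi_{\tb}$}

\begin{definition}
Let $\pi$ be an $\Eb$-representation, and $\Pi$ an $\Fb$-representation, of a product of groups $GL_j(D)$, both of finite length. We call $\Pi$ a \textbf{model} of $\pi$ if it has finite injective dimension and
\[\dim\Hom_K(\bar\sigma,\Pi)=\dim\Hom_K(\sigma,\pi)\]
for every compact open subgroup $K$ and every finite-dimensional smooth $\Eb$-representation $\sigma$ of $K$, with reduction $\bar\sigma$.
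\end{definition}

By the proof of Lemma~\ref{lem:euler}, $\Pi^{K'}$ is projective over $\Fb[K/K']$. The displayed condition says that its projective lift has generic fibre $\pi^{K'}$, for all $K$ and $K'$. For representations of $G$, Lemma~\ref{lem:gen} shows that the condition is also equivalent to
\begin{equation}\label{eq:model}
\chi(\red V,\Pi)=\chi(V,\pi)\quad\text{for all }V\in R_{\Eb}(G).
\end{equation}

\begin{lemma}\label{lem:induction}
If $\Pi_i$ is a model of $\pi_i$ for $1\le i\le r$, then $\prod_i\Pi_i$ is a model of $\prod_i\pi_i$.
\end{lemma}

\begin{proof}
We first show that $\bigotimes\Pi_i$ is a model of $\bigotimes\pi_i$. For admissible $\Pi$, the space $\Ext^j(V,\Pi)$ is dual to $\Tor_j(\Pi^\vee,V)$, formed over the full Hecke algebra. So the injective dimension of $\Pi$ is the flat dimension of $\Pi^\vee$, and finiteness of the latter is preserved by external tensor products. The condition on projective lifts is clear for subgroups that are products. It passes to open subgroups by Frobenius reciprocity, and every compact open subgroup lies in the product of its projections.

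Now let $Q$ be the parabolic subgroup from which we induce, with Levi quotient $L$. The functor $\Ind_Q^G$ preserves finite length. It is exact and has an exact left adjoint, so it also preserves finite injective dimension. Mackey's formula gives, over either field,
\[\Hom_K(\sigma,\Ind_Q^G\pi)=\bigoplus_{g\in Q\backslash G/K}\Hom_{K_g}(\sigma_g,\pi).\]
Here $K_g$ is the image of $Q\cap gKg^{-1}$ in $L$, and $\sigma_g$ is the space of coinvariants of ${}^g\sigma$ under the kernel. That kernel is pro-$p$, so $\sigma\mapsto\sigma_g$ commutes with reduction. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:regular}
Let $\zeta$ be the restriction to $\tilde P$ of a relevant type of dimension $n$. Then $\bigoplus_\tau\pi_\tau$, the sum being over the regular relevant types with $\zeta(\tau)=\zeta$, has a model $\Pi_\zeta$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:types}(4), the components $\sfr$ with $\zeta(\sfr)=\zeta$ all belong to one $\kappa$. Let $S$ be the set of semisimple classes $s$ of $\Gc$ with $\zeta(\sfr(s))=\zeta$. Let $e_S\in\Eb[\Gc]$ be the central idempotent attached to $\bigcup_{s\in S}\Ec(s)$. By \eqref{eq:blocks} and (F3), $e_S\in\Ob[\Gc]$.

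By Theorem~\ref{thm:types}(2), $e_S$ acts on $\KK(\pi)$, for every $\pi\in\Rep_{\Eb}(G)_\kappa$, as the projection onto the Bernstein components with $\zeta(\sfr)=\zeta$. It is therefore central in $H_{\Eb}$. Hence it is central in $H_{\Ob}$, and its image is central in $H_{\Fb}$. Let $M$ be the $H_{\Fb}$-module of Theorem~\ref{thm:hecke}(3), and let $\Pi_\zeta\in\Rep_{\Fb}(G)_\kappa$ correspond to the direct summand $e_SM$. It has finite length, and it has finite injective dimension by Theorem~\ref{thm:hecke}(2).

By Lemma~\ref{lem:gen}, it is enough to check \eqref{eq:model} for $V=\II(\nu)$, where $\nu\in\Ec(s)$ and $s$ is normalised. Both sides vanish if $V$ belongs to a different $\kappa$. Otherwise, as $e_S\Gamma$ is projective, the left side is
\[\dim\Hom_\Gc(\bar\nu,e_S\Gamma\otimes\Fb)=\dim\Hom_\Gc(\nu,e_S\Gamma\otimes\Eb).\]
By (F2), this is $\dim\Hom_\Gc(\nu,\Gamma_s)$ if $s\in S$, and zero if not. On the right side, only the regular type belonging to $\sfr(s)$ can contribute, and it occurs exactly when $s\in S$. By Theorem~\ref{thm:types}(3), its contribution is $\dim\Hom_\Gc(\nu,\Gamma_s)$.
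\end{proof}

Let $\tb$ be a relevant type of dimension $n$ over $\Fb$, with indecomposable summands $\tb_1,\dots,\tb_r$. Apply Proposition~\ref{prop:regular} to each of the groups $GL_{\dim\tb_i/d}(D)$, and put
\[\Pi_{\tb}=\Pi_{\zeta(\tb_1)}\times\dots\times\Pi_{\zeta(\tb_r)}.\]
A direct sum of types is relevant if and only if each summand is. So Lemma~\ref{lem:induction} and Proposition~\ref{prop:mult} give
\begin{equation}\label{eq:key}
\chi(\red V,\Pi_{\tb})=\sum_{\tau\ \mathrm{relevant}}e(\tau,\tb)\,\chi(V,\pi_\tau)\quad\text{for all }V\in R_{\Eb}(G).
\end{equation}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
The formula $\cycb(V)=\sum_{\tb}\chi(V,\Pi_{\tb})[\tb]$ defines the unique homomorphism $R_{\Fb}(G)\to\Zc^D_{\Fb}$ for which \eqref{eq:main} commutes. Both $\cyc$ and $\cycb$ are isomorphisms.
\end{theorem}

\begin{proof}
Equation \eqref{eq:key} and Corollary~\ref{cor:mult}(2) say that $\cycb\circ\red=\red\circ\cyc$. Since $\red:R_{\Eb}(G)\to R_{\Fb}(G)$ is surjective, it follows that the sum defining $\cycb$ is finite and that $\cycb$ is unique. The map $\cyc$ is bijective by Proposition~\ref{prop:char0}. Corollary~\ref{cor:mult}(2) then shows that $\cycb$ is surjective.

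It remains to show that $\cycb$ is injective. Let
\[A=\bigoplus_{(\kappa,t)}R_{\sfr(t)}\subset R_{\Eb}(G),\]
where $t$ runs over the normalised classes with $t=t^\circ$. By Lemma~\ref{lem:gen}, $R_{\Fb}(G)$ is generated by the $\II(\bar\nu)$ with $\nu\in\Ec(s)$ and $s$ normalised. By (F3), such an element lies in $\red(R_{\sfr(s^\circ)})$. Hence $\red(A)=R_{\Fb}(G)$, and it suffices to show that $\red$ is injective on $\cyc(A)=\bigoplus\Zc_{\sfr(t)}$.

Let $\tau=\bigoplus_i\tau(\theta_i,o_i,a_i)$ belong to $\sfr(t)$. By Theorem~\ref{thm:types}(4), the distinct cuspidal classes in $\sfr(t)$ have distinct invariants $\theta$. So, once $(\kappa,t)$ is given, $o_i$ is determined by $\theta_i$. Corollary~\ref{cor:mult}(1) now gives
\[\red[\tau]=[\tb],\qquad\tb=\bigoplus_i\tb(\theta_i,a_i|o_i|).\]
By Theorem~\ref{thm:types}(4) and \eqref{eq:blocks}, $\zeta(\tb)$ determines $(\kappa,t)$. It therefore determines the $o_i$, and so $\tb$ determines $\tau$. Thus $\red$ sends distinct basis elements of $\cyc(A)$ to distinct basis elements of $\Zc^D_{\Fb}$, as required.
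\end{proof}

\begin{corollary}\label{cor:BM}
The corollary stated in the introduction holds. In particular, \cite[Conjecture~4.5]{Sho18} is true for every $l\neq p$.
\end{corollary}

\begin{proof}
Apply $i^*$ to the identity $\red\cyc(V)=\cycb(\red V)$ for $V=\cInd_K^G\sigma^\vee$, and use \eqref{eq:pullback} and Lemma~\ref{lem:euler}. This gives the first assertion.

When $D=F$, each generic irreducible representation of type $\tau$ is a possible choice of $\pi_\tau$. So for $K=GL_n(\Oc_F)$, the map $\sigma\mapsto i^*\cyc(\cInd_K^G\sigma^\vee)$ is the cycle map of \cite[Definition~4.4]{Sho18}. We have shown that its composite with $\red$ kills every virtual representation whose reduction is zero. This is equivalent to the conjecture, and may be checked after enlarging $E$.
\end{proof}

The injectivity of $\cycb$ gives a converse, describing all the congruences between these cycles.

\begin{corollary}
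Let $\sigma$ be a virtual $\Eb$-representation of a compact open subgroup $K\subset G$. The cycle $\sum_\tau\dim\Hom_K(\sigma^\vee,\pi_\tau)Z(R^\square(\rb,\tau)\otimes\FF)$ vanishes for every $\rb$ (over every sufficiently large $\FF$) if and only if $\cInd_K^G\red(\sigma^\vee)=0$ in $R_{\Fb}(G)$.
\end{corollary}

\begin{proof}
Every component of the special fibre of $\Xf_\zeta$ has a point over a finite field. So a cycle in $\Zc_{\Fb}$ vanishes if and only if all its pullbacks $i^*$ do. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}
The inclusions $\Zc_C^D\subset\Zc_C$ induce split injections $R_C(GL_m(D))\to R_C(GL_n(F))$, for $C=\Eb$ and $C=\Fb$, and these commute with $\red$.\qed
\end{corollary}

\section{Hecke algebras}\label{sec:hecke}

We now prove Theorem~\ref{thm:hecke}. Until section~\ref{sec:end} we work with a single factor $G'=GL_m(D)$. Here $D$ has uniformiser $\varpi$ and residue field $k$, and $K=GL_m(\Oc_D)$, $\Gc=K/K_1=GL_m(k)$.

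\subsection{The Cartan decomposition}
Let $\epsilon$ be the idempotent attached to $K_1$. For $\lambda\in\ZZ^m$ put $\varpi^\lambda=\operatorname{diag}(\varpi^{\lambda_i})$ and $t_\lambda=\epsilon\varpi^\lambda\epsilon$. Suppose that $\lambda$ is dominant, so $\lambda_1\geq\dots\geq\lambda_m$. Let $L_\lambda\subset\Gc$ be the associated block diagonal Levi subgroup, and $U_\lambda$, $U_\lambda^-$ the upper and lower unipotent radicals. Let $\gamma_\lambda$ be the automorphism of $L_\lambda$ induced by conjugation by $\varpi^\lambda$. For dominant $\lambda$ and $\mu$, the Iwahori factorisation of $K_1$ gives
\begin{equation}\label{eq:relations}
t_\mu t_\lambda=t_{\mu+\lambda},\qquad u^-t_\lambda=t_\lambda=t_\lambda u,\qquad t_\lambda x=\gamma_\lambda(x)t_\lambda
\end{equation}
for $u^-\in U^-_\lambda$, $u\in U_\lambda$ and $x\in L_\lambda$.

By the Cartan decomposition, $H=\bigoplus H_\lambda$ over dominant $\lambda$, where $H_\lambda=H_0t_\lambda H_0$. Computing the image of $K\cap\varpi^{-\lambda}K\varpi^\lambda$ in $\Gc\times\Gc$ shows that the elements $gt_\lambda g'$ form a basis of $H_\lambda$ indexed by
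\begin{equation}\label{eq:basis}
(\Gc/U_\lambda^-)\times^{L_\lambda}(U_\lambda\backslash\Gc),
\end{equation}
the two actions of $L_\lambda$ being matched by $\gamma_\lambda$. In particular, $H_\lambda$ is a permutation module with $p$-group stabilisers on each side, and so is projective over $H_0$.

For $1\le r\le m$ let $\omega_r=(1^r,0^{m-r})$. If $\omega=\omega_r$, then $\varpi^\omega K_1\varpi^{-\omega}$ lies in $K$ and has image $U^-_\omega$ in $\Gc$. Writing $e^-_\omega\in H_0$ for the idempotent of $U_\omega^-$, we get $t_\omega=e^-_\omega\varpi^\omega$. Hence, for every permutation matrix $w$,
\begin{equation}\label{eq:minuscule}
t_\omega\,w\,t_\lambda=e_\omega^-\,t_{\omega+w\lambda}\,w.
\end{equation}
Since $\Gc=\bigcup_wU_\omega L_\omega wL_\lambda U_\lambda^-$, equations \eqref{eq:relations} and \eqref{eq:minuscule} compute $t_\omega gt_\lambda$ for all $g\in\Gc$. This gives the following lemma, which may be compared with the presentation of $H$ in \cite{Chi17}.

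\begin{lemma}\label{lem:residual}
The algebra $H$, together with its subalgebra $H_0=C[\Gc]$, depends only on $m$, $k$ and $\gamma$.
\end{lemma}

\begin{proof}
The basis \eqref{eq:basis} depends only on these data. So does left multiplication on it by $H_0$ and by the $t_{\omega_r}$. These elements, together with $t_{\omega_m}^{-1}$, generate $H$.
\end{proof}

Let $\Lambda$ be the free commutative monoid generated by $\omega_1,\dots,\omega_m$. Let $H^+=\bigoplus_{\lambda\in\Lambda}H_\lambda$ be the subalgebra of functions supported on integral matrices. It is graded by $\sum\lambda_i$, with degree zero part $H_0$. We have $H=H^+[z^{-1}]$, where $z$ is the central element given by a uniformiser of the centre of $D$.

Order $\Lambda\subset\ZZ^m$ lexicographically. This is a well-ordering compatible with addition. For $\omega=\omega_r$, equation \eqref{eq:minuscule} shows that $H_\omega H_\lambda\subset\sum_{\mu\le\lambda+\omega}H_\mu$. For $a\in H_\omega$ and $y\in H_\lambda$, write $a*y$ for the component of $ay$ in $H_{\lambda+\omega}$.

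\begin{lemma}\label{lem:injective}
Let $\lambda\in\Lambda$ and $\omega=\omega_r$, and suppose that $L_{\lambda+\omega}=L_\lambda$. Then there is $a\in H_\omega$ such that $y\mapsto a*y$ is injective on $H_\lambda$.
\end{lemma}

\begin{proof}
Write $L,U,U^-$ for $L_\omega,U_\omega,U_\omega^-$, and $e,e^-$ for the idempotents of $U,U^-$. The hypothesis says that $L_\lambda\subset L$, so $U^-\subset U_\lambda^-$. Let $g_1,\dots,g_N$ represent $\Gc/LU^-$, and put $Y_\lambda=C[L]t_\lambda H_0$. By \eqref{eq:basis} we have $H_\lambda=\bigoplus_jg_jY_\lambda$, and likewise for $\lambda+\omega$. Multiplication by $t_\omega$ maps $Y_\lambda$ onto $Y_{\lambda+\omega}$. It is bijective, since the two spaces have the same dimension.

Let $\operatorname{pr}:H_0\to C[L]$ be the linear map that sends $uxu^-\in ULU^-$ to $x$, and the other elements of $\Gc$ to zero. Comparing Euclidean norms shows that $\omega+w\lambda$ is a permutation of $\omega+\lambda$ only if $w\in L$. So \eqref{eq:relations} and \eqref{eq:minuscule} give
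\[t_\omega*(hy)=t_\omega\operatorname{pr}(h)y\qquad(h\in H_0,\ y\in Y_\lambda).\]

For $b\in eH_0$ and $h\in H_0e^-$, the coefficient of $1$ in $\operatorname{pr}(bh)$ is $|U|^2$ times the coefficient of $1$ in $bh$. This pairing is perfect, because $h\mapsto he$ is an isomorphism $H_0e^-\to H_0e$ by the theorem of Howlett and Lehrer \cite{HL}. Hence every right $C[L]$-linear map $H_0e^-\to C[L]$ has the form $h\mapsto\operatorname{pr}(bh)$. The $g_je^-$ are a $C[L]$-basis of $H_0e^-$, so there are $b_i\in H_0$ with $\operatorname{pr}(b_ig_j)=\delta_{ij}$. Put $a=\sum_ig_it_\omega b_i$. For $y_j\in Y_\lambda$ we have
\[a*\sum_jg_jy_j=\sum_jg_jt_\omega y_j,\]
which vanishes only if every $y_j$ does.
\end{proof}

\subsection{A resolution}
The next argument is modelled on the resolutions of Schneider--Stuhler \cite{SchSt} and Meyer--Solleveld \cite{MeSo}.

\begin{lemma}\label{lem:resolution}
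Regard $H_0$ as the quotient of $H^+$ by its part of positive degree. Then $H_0$ has projective dimension at most $m$ as a right $H^+$-module.
\end{lemma}

\begin{proof}
Let $\Lc_0=\Oc_D^m$. For a lattice $\Lc=g\Lc_0$ in $D^m$, put $K_1(\Lc)=gK_1g^{-1}$. Let $\mathcal V(\Lc)$ be the span of the $h\epsilon$, for $h\in G'$ with $h\Lc_0\subset\Lc$. It is a right $H^+$-module, and $\mathcal V(\Lc)^{K_1(\Lc)}=gH^+$ is free of rank one.

Consider chains $c=(\Lc_0\supsetneq\Lc_1\supsetneq\dots\supsetneq\Lc_j)$ with $\Lc_j\supset\Lc_0\varpi$, so that $0\le j\le m$. The group $K_1(\Lc_i)$ stabilises every lattice between $\Lc_0\varpi$ and $\Lc_0$ that is comparable with $\Lc_i$. So the $K_1(\Lc_i)$ normalise one another, and generate a pro-$p$ group $K_c$. The module $P_c=\mathcal V(\Lc_j)^{K_c}$ is a direct summand of $\mathcal V(\Lc_j)^{K_1(\Lc_j)}$, and hence is projective. Deleting from $c$ a lattice $\Lc_i$ with $i\geq1$ gives a chain $c'$ with $P_c\subset P_{c'}$. The alternating sums of these inclusions define a complex
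\[0\to P_m\to\dots\to P_1\to P_0=H^+,\]
where $P_j$ is the direct sum of the $P_c$ over the chains of length $j$.

As a complex of vector spaces, $P_\bullet$ decomposes according to the value of $\Lc^*=h\Lc_0+\Lc_0\varpi$ on the support. Let $W\subset H^+$ be the space of functions supported on those $h$ giving a fixed $\Lc^*$. The corresponding summand of $P_\bullet$ has terms $W^{K_c}$, for the chains $c$ with $\Lc_j\supset\Lc^*$. If $\Lc^*=\Lc_0$, this summand is $H_0$ in degree zero.

Suppose that $\Lc^*\neq\Lc_0$. The space $W$ is spanned by elements $gt_\lambda g'$ with $\Lc^*=g\varpi^{\omega_r}\Lc_0$, where $r$ is the number of non-zero entries of $\lambda$. The image of $K_1(\Lc^*)$ in $\Gc$ is $gU^-_{\omega_r}g^{-1}\subset gU^-_\lambda g^{-1}$. So $K_1(\Lc^*)$ acts trivially on $W$. Appending $\Lc^*$ to a chain therefore leaves $W^{K_c}$ unchanged, and defines a contracting homotopy of this summand. Thus $P_\bullet$ is a resolution of $H_0$.
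\end{proof}

\subsection{Extending the Gelfand--Graev representation}
The following is a version, for division algebras, of the computation of automorphic functions in \cite[\S2]{HNY}.

\begin{lemma}\label{lem:kloosterman}
There is an $H$-module $M$ whose restriction to $H_0$ is $\Gamma\otimes C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:residual}, we may assume that $D$ is the skew Laurent series field $k((\varpi))$, in which $\varpi x=\gamma(x)\varpi$ for $x\in k$. Let $A=k[\varpi^{-1}]$, let $\mathfrak t\cong k^m$ be the ring of diagonal matrices over $k$, and put
\[\varrho=E_{1,2}+\dots+E_{m-1,m}+\varpi^{-1}E_{m,1},\]
where the $E_{i,j}$ are the matrix units. Then $\varrho$ normalises $\mathfrak t$, and $\bigoplus_{j\geq0}\mathfrak t\varrho^j$ is the ring of matrices over $A$ that are upper triangular modulo $\varpi^{-1}$. Let $N$ be the group of units of this ring of the form $u=1+x_1\varrho+x_2\varrho^2+\cdots$. Fix a non-trivial character $\psi_0:\FF_p\to C^\times$, and put $\psi(u)=\psi_0(\operatorname{tr}_{\mathfrak t/\FF_p}x_1)$. This character of $N$ is invariant under conjugation by $\varrho$. Extend it to $\tilde N=N\rtimes\varrho^\ZZ$ by $\psi(\varrho)=1$, and let
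\[M=\{\varphi:G'/K_1\to C\ :\ \varphi(ug)=\psi(u)\varphi(g)\text{ for }u\in\tilde N\}.\]
Right translation makes $M$ an $H$-module.

We claim that $G'=\bigcup_{\lambda\in\ZZ^m}N\varpi^\lambda K$. Given $g\in G'$, let $\lambda_i$ be the least valuation of an entry in its $i$th row $g_i$. Then $g=\varpi^\lambda h$ with $h$ integral. If $h\notin K$, its rows satisfy a non-trivial relation $\sum c_ih_i\equiv0\bmod\varpi$ with $c_i\in k$. Among the indices with $c_i\neq0$, choose $j$ with $\lambda_j$ minimal, and replace $g_j$ by $\sum_i\varpi^{\lambda_j}c_i\varpi^{-\lambda_i}g_i$. This row operation lies in $GL_m(A)$ and increases $\sum\lambda_i$. It preserves the valuation of the reduced norm of $g$, which is an upper bound for $\sum\lambda_i$. So the process stops, and $g\in GL_m(A)\varpi^\lambda K$ for some $\lambda$, which we may take to be dominant.

Now $GL_m(A)=N\cdot GL_m(k)$ and $GL_m(k)=\bigcup_wUwB^-$, where $U\subset N$ is the upper unitriangular group and $B^-$ is the lower triangular group. As $B^-\varpi^\lambda\subset\varpi^\lambda K$, the claim follows.

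A function $\varphi\in M$ vanishes on $\varpi^\lambda K$ if there is $u\in N$ with $\psi(u)\neq1$ and $\varpi^{-\lambda}u\varpi^\lambda\in K_1$. If $\lambda_{i+1}>\lambda_i$, we can take $u=1+cE_{i,i+1}$ for a suitable $c\in k$. If $\lambda_1>\lambda_m+1$, we can take $u=1+c\varpi^{-1}E_{m,1}$. In the remaining cases $\lambda_1\geq\dots\geq\lambda_m\geq\lambda_1-1$, and then $\varpi^\lambda K=\varrho^jK$ for some $j$. So $\varphi$ is supported on $\tilde NK$.

Finally, $\tilde N\cap K=U$. Indeed, $M_m(A)\cap K=GL_m(k)$, so $N\cap K=U$. For $j>0$, the elements of $N\varrho^j$ lie in $M_m(A)$ and are nilpotent modulo $\varpi^{-1}$, so they are not in $K$; the case $j<0$ follows by inversion. Restriction to $K$ therefore identifies $M$ with $\Ind_U^\Gc\psi=\Gamma\otimes C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hecke}}\label{sec:end}
Let $G'$ again be a product. Define $H^+$, $H_\lambda$ and $z$ by taking tensor products, and let $\Lambda$ be the product of the monoids above, ordered lexicographically. Lemmas~\ref{lem:injective}, \ref{lem:resolution} and~\ref{lem:kloosterman} pass to tensor products, with $m$ replaced by $\sum m_i$. In particular, part (3) holds.

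For part (1), we first show that $H^+$ is left noetherian. For a left ideal $I$, let $I_\lambda$ be the projection to $H_\lambda$ of $I\cap\sum_{\mu\le\lambda}H_\mu$. Then $H_\omega*I_\lambda\subset I_{\lambda+\omega}$ for each generator $\omega$ of $\Lambda$. Applying Lemma~\ref{lem:injective} repeatedly, we find that
\begin{equation}\label{eq:monotone}
\dim I_{\lambda+\mu}\geq\dim I_\lambda\quad\text{whenever }\mu\in\Lambda\text{ and }L_{\lambda+\mu}=L_\lambda.
\end{equation}

Since $\dim H_\lambda\le|\Gc|^2$, the pair $(L_\lambda,\dim I_\lambda)$ takes only finitely many values. By Dickson's lemma, each of its level sets has only finitely many elements that are minimal for divisibility in $\Lambda$. Choose a finitely generated left ideal $I'\subset I$ with $I'_\lambda=I_\lambda$ for all these minimal $\lambda$. Applying \eqref{eq:monotone} to $I'$ shows that $I'_\lambda=I_\lambda$ for every $\lambda$. As $\Lambda$ is well-ordered, $I'=I$. Thus $H^+$ is left noetherian, and so is its central localisation $H$.

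We now use a theorem of Quillen \cite[\S6, Theorem~7]{Qui}. Let $B$ be a left noetherian, non-negatively graded ring. Suppose that $B$ is flat as a right $B_0$-module, and that $B_0$ has finite flat dimension as a right $B$-module. Then $B\otimes_{B_0}-$ induces an isomorphism between the Grothendieck groups of finitely generated (ungraded) modules. By \eqref{eq:basis} and Lemma~\ref{lem:resolution}, this applies to $B=H^+$. Every finitely generated $H$-module is the localisation of a finitely generated $H^+$-module, and localisation is exact. This proves (1).

For part (2), let $X$ be a finite-dimensional $H$-module that is projective over $H_0$. Its linear dual $X^*$ is a right $H^+$-module, also projective over $H_0$. Filter $H^+$ by degree, and give $X^*$ the filtration with a single jump in degree zero. Then $\operatorname{gr}X^*$ is a direct summand of a sum of copies of the $H^+$-module $H_0$. It has finite projective dimension by Lemma~\ref{lem:resolution}. The projective dimension of a filtered module is at most that of its associated graded module \cite[7.6.17--18]{MR}. So $X^*$ has finite projective dimension over $H^+$ and, on inverting $z$, over $H$. Since $\Ext^i_H(V,X)$ is dual to $\Tor_i^H(X^*,V)$, part (2) follows.

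For part (4), parabolic induction for finite general linear groups is transitive and independent of the parabolic subgroup. We may therefore assume that $G'=GL_m(D)$, that $\nu=\nu_1\otimes\nu_2$ is a representation of $L_\omega$ for some $\omega=\omega_r$, and that $\nu'$ is its twist by $\gamma_\omega$. The groups
\[P=K\cap\varpi^{-\omega}K\varpi^\omega,\qquad P^-=\varpi^\omega P\varpi^{-\omega}\]
are the inverse images in $K$ of $L_\omega U_\omega$ and $L_\omega U_\omega^-$. Conjugation by $\varpi^\omega$ induces $\gamma_\omega$ on their common quotient $L_\omega$. Hence $\cInd_P^{G'}\nu\cong\cInd_{P^-}^{G'}\nu'$. Taking $K_1$-invariants gives
\[H\otimes_{H_0}\Ind_{L_\omega U_\omega}^\Gc\nu\cong H\otimes_{H_0}\Ind_{L_\omega U^-_\omega}^\Gc\nu',\]
which is the required isomorphism.\qed

\begin{thebibliography}{DHKM24}

\bibitem[Bad02]{Bad} A.~I. Badulescu, \emph{Correspondance de Jacquet--Langlands pour les corps locaux de caract\'eristique non nulle}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{35} (2002).

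\bibitem[BL23]{BL} A.~Bartels and W.~L\"uck, \emph{Algebraic $K$-theory of reductive $p$-adic groups}, arXiv:2306.03452.

\bibitem[BM89]{BM} M.~Brou\'e and J.~Michel, \emph{Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini}, J. Reine Angew. Math. \textbf{395} (1989).

\bibitem[Chi17]{Chi17} G.~Chinello, \emph{Hecke algebra with respect to the pro-$p$-radical of a maximal compact open subgroup for $GL(n,F)$ and its inner forms}, J. Algebra \textbf{478} (2017).

\bibitem[Chi18]{Chi18} G.~Chinello, \emph{Blocks of the category of smooth $\ell$-modular representations of $GL(n,F)$ and its inner forms: reduction to level $0$}, Algebra Number Theory \textbf{12} (2018), 1675--1713.

\bibitem[CHT08]{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008).

\bibitem[Dat00]{Dat00} J.-F. Dat, \emph{On the $K_0$ of a $p$-adic group}, Invent. Math. \textbf{140} (2000).

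\bibitem[DHKM24]{DHKM} J.-F. Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[DKV84]{DKV} P.~Deligne, D.~Kazhdan and M.-F. Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[Dot25]{Dot25} A.~Dotto, \emph{Breuil--M\'ezard conjectures for central division algebras}, Algebra Number Theory \textbf{19} (2025).

\bibitem[EGH22]{EGH} M.~Emerton, T.~Gee and E.~Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.

\bibitem[GH91]{GH} M.~Geck and G.~Hiss, \emph{Basic sets of Brauer characters of finite groups of Lie type}, J. Reine Angew. Math. \textbf{418} (1991).

\bibitem[HT01]{HT} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

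\bibitem[HNY13]{HNY} J.~Heinloth, B.-C. Ng\^o and Z.~Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. \textbf{177} (2013).

\bibitem[HL94]{HL} R.~B. Howlett and G.~I. Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra \textbf{165} (1994).

\bibitem[Isa76]{Isa} I.~M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.

\bibitem[LRS93]{LRS} G.~Laumon, M.~Rapoport and U.~Stuhler, \emph{$\mathcal D$-elliptic sheaves and the Langlands correspondence}, Invent. Math. \textbf{113} (1993).

\bibitem[MR01]{MR} J.~C. McConnell and J.~C. Robson, \emph{Noncommutative Noetherian rings}, Grad. Stud. Math. 30, 2001.

\bibitem[MeS10]{MeSo} R.~Meyer and M.~Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. \textbf{647} (2010).

\bibitem[MS14a]{MSc} A.~M\'inguez and V.~S\'echerre, \emph{Repr\'esentations lisses modulo $\ell$ de $GL_m(D)$}, Duke Math. J. \textbf{163} (2014).

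\bibitem[MS14b]{MSt} A.~M\'inguez and V.~S\'echerre, \emph{Types modulo $\ell$ pour les formes int\'erieures de $GL_n$ sur un corps local non archim\'edien}, Proc. Lond. Math. Soc. \textbf{109} (2014).

\bibitem[MS17]{MSj} A.~M\'inguez and V.~S\'echerre, \emph{Correspondance de Jacquet--Langlands locale et congruences modulo $\ell$}, Invent. Math. \textbf{208} (2017).

\bibitem[Qui73]{Qui} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, 1973.

\bibitem[ScS97]{SchSt} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).

\bibitem[SZ99]{SZ} P.~Schneider and E.-W. Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. \textbf{517} (1999).

\bibitem[SS16]{SS16} V.~S\'echerre and S.~Stevens, \emph{Block decomposition of the category of $\ell$-modular smooth representations of $GL_n(F)$ and its inner forms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

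\bibitem[SS19]{SS19} V.~S\'echerre and S.~Stevens, \emph{Towards an explicit local Jacquet--Langlands correspondence beyond the cuspidal case}, Compos. Math. \textbf{155} (2019).

\bibitem[Ser77]{Ser} J.-P. Serre, \emph{Linear representations of finite groups}, Grad. Texts in Math. 42, 1977.

\bibitem[Sho18]{Sho18} J.~Shotton, \emph{The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. \textbf{167} (2018), 603--678.

\bibitem[Sho22]{Sho22} J.~Shotton, \emph{Generic local deformation rings when $l\neq p$}, Compos. Math. \textbf{158} (2022), 721--749.

\bibitem[Tad90]{Tad} M.~Tadi\'c, \emph{Induced representations of $GL(n,A)$ for $p$-adic division algebras $A$}, J. Reine Angew. Math. \textbf{405} (1990).

\bibitem[Vig01]{Vig} M.-F. Vign\'eras, \emph{Correspondance de Langlands semi-simple pour $GL(n,F)$ modulo $\ell\neq p$}, Invent. Math. \textbf{144} (2001).

\bibitem[Yao18]{Yao} Z.~Yao, \emph{The Breuil--M\'ezard conjecture for function fields}, arXiv:1808.09433.

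\bibitem[Zel81]{Zel} A.~V. Zelevinsky, \emph{Representations of finite classical groups}, Lecture Notes in Math. 869, 1981.

\bibitem[Zhu20]{Zhu} X.~Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\end{thebibliography}
\end{document}
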